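# Global multidimensional shock waves for the compressible Euler equations driven by convex pistons of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex body in a gas at rest suddenly starts to expand with constant normal speed. For the isentropic Euler equations in any dimension $n\ge2$, we prove that if the body is analytic and positively curved and the Mach number is large, then the flow exists for all time and contains exactly one shock. The body need not be symmetric or close to a ball, and the shock generates vorticity of order one. The thin shock layer approximation holds uniformly in time, and the flow converges to Taylor's self-similar solution with any rate $t^{-m_0}$, $m_0<1$.

**Contents**

- §1. Introduction
- §2. Reformulation, background solutions and an approximate solution
- §3. Existence on a long time interval
- §4. The linearized problem at Taylor's solution
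- §5. Proof of Theorem 1.1

## §1. Introduction

Multidimensional shock fronts are known to exist for short times by the work of Majda [13]; see [10] for analytic data. The published global results without symmetry concern potential flow [6, 7, 12]. The closest one is due to Li, Witt and Yin [12]. They treat a fast pointed piston whose deviation from a sphere is small, depending on its speed. Their background is the potential version of Taylor's solution [16], whose self-similar perturbations were studied in [3].

Potential flow discards the vorticity created by a curved shock. For the Euler equations, the published global results on the piston problem that we know assume planar or radial symmetry. Spherical weak solutions are constructed in [2, 9]. At high Mach number, piecewise smooth solutions are obtained in [11] in one dimension, and in [17] for small radial perturbations of Taylor's flow when $1<\gamma<3/2$. In this paper we treat the Euler equations and a piston that is far from any symmetric one.

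Consider
$$\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla_xP=0 \tag{1.1}$$
with $P$ proportional to $\rho^\gamma$, $\gamma>1$. Choose units in which the piston speed and the density of the static gas equal $1$, and write $P=(\kappa\rho)^\gamma$. The Mach number of the piston is $(\gamma\kappa^\gamma)^{-1/2}$, so a fast piston corresponds to small $\kappa$.

Let $K\subset\mathbb R^n$ be a compact convex body with real analytic boundary and positive principal curvatures. Let $X:\mathbb S^{n-1}\to\partial K$ be the inverse Gauss map. Then $B=dX$ is the matrix of radii of curvature. Points outside $K$ are written as $x=X(\omega)+r\omega$, where $r=\operatorname{dist}(x,K)$.

The piston surface is $\Sigma=\{r=t\}$, and
$$\mathbf u\cdot\omega=1\quad\text{on }\Sigma. \tag{1.2}$$
We look for a shock $\Gamma=\{r=\zeta(t,\omega)\}$ with $\zeta(0,\omega)=0$, ahead of which $(\rho,\mathbf u)=(1,0)$. If $\mathbf n$ is its unit normal and $\mathsf s$ its speed, the jump and entropy conditions are
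$$\mathbf u=|\mathbf u|\mathbf n,\qquad \rho(\mathsf s-|\mathbf u|)=\mathsf s,\qquad P-\kappa^\gamma=\mathsf s|\mathbf u|,\qquad \rho>1\quad\text{on }\Gamma. \tag{1.3}$$
We write $\Omega_+=\{t<r<\zeta\}$.

When $K$ is a point, Taylor's solution has the shock $r=s_0t$ and the profile $(\hat\rho,\hat u)(r/t)$. For general $K$, put
$$\mathcal M(t,\omega)=\int_0^t\det(B+t')\,dt',\qquad H=\frac{\mathcal M}{\det(B+t)},\qquad S=H(B+t)^{-1},\qquad b=\operatorname{tr}S. \tag{1.4}$$
Thus $H$ is the mass swept up per unit area of the piston, and $\partial_tH=1-b$. Let $z=(r-t)/(\zeta-t)\in[0,1]$, and define $t_z$ by $\mathcal M(t_z,\omega)=z\mathcal M(t,\omega)$.

Our main result is the following.

**Theorem 1.1.** *Let $n\ge2$, $\gamma>1$, $0<m_0<1$, and let $K$ be as above. There are $\kappa_0>0$ and $C$ such that, for $0<\kappa<\kappa_0$, problem (1.1)–(1.3) has a solution for all $t>0$. The shock is smooth. The flow is smooth in $\Omega_+\cup\Gamma$ and locally Lipschitz up to $\Sigma$ for $t>0$. Moreover:*

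*(i) Everywhere in $\Omega_+$,*
$$\Big|\frac{\zeta-t}{\kappa H}-1\Big|+|\kappa\rho-1|\le C\kappa,\qquad \big|\mathbf u-(1-\kappa bz)\omega+\kappa(B+t)^{-1}(\nabla_\omega H)(t_z,\omega)\big|\le C\kappa^2 .$$

*(ii) For $t\ge1$, with $\hat s=1+z(s_0-1)$,*
$$\Big|\frac\zeta t-s_0\Big|+\Big|\frac{\rho}{\hat\rho(\hat s)}-1\Big|+|\mathbf u-\hat u(\hat s)\omega|\le C\kappa\,t^{-m_0}.$$

**Remark 1.1.** The body is chosen first and the Mach number afterwards. For example, $K$ may be an ellipsoid with arbitrary axes. Part (i) justifies for this problem, uniformly in time, the leading terms of formal thin shock layer theory [4].

**Remark 1.2.** On compact time intervals in $(0,\infty)$, the vorticity behind the shock is $\omega\wedge(B+t)^{-1}\nabla_\omega b+O(\kappa)$; see §5. Since $b=t\operatorname{tr}B^{-1}+O(t^2)$, the leading term vanishes identically only if $\partial K$ has constant mean curvature, that is, only for a ball. The flow is therefore rotational even in the hypersonic limit.

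**Remark 1.3.** The proof uses the analyticity of $\partial K$, the constant normal speed and the isentropic pressure law. We do not treat merely smooth bodies or variable entropy, and we do not discuss uniqueness.

We now describe the proof. There are two obstacles.

The first is that, for bounded times, the data are large and the limit $\kappa\to0$ is singular. We use $\theta=\log\mathcal M(t,\omega)$ as time. In this variable the fast acoustic waves that cross the layer obey a system with constant leading coefficients, whatever the shape of $K$. After a rescaling, every other term that loses a derivative has size $\kappa^{1/4}$. A Cauchy–Kovalevskaya argument (cf. [15]) around a high order approximate solution (cf. [8]) then gives existence up to $t=\kappa^{-N}$ for any $N$. By that time the flow is within a high power of $\kappa$ of Taylor's.

The second is that the shock creates vorticity, so the multipliers of [12] are not available. We reduce the linearization at Taylor's flow to a scalar stability function in the spirit of [5], and bound it from below at all frequencies. The resulting linear estimate loses derivatives. We pay for this with a radius of analyticity that decreases at the rate $\theta^{-2}$, which costs only powers of $\log t$. A linear stability condition is combined with a slow loss of analyticity in a different setting in [14].

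Throughout, $C$ and $c$ are positive constants independent of $\kappa$, and $\epsilon=\sqrt\kappa$. We fix
$$\sigma=m_0/n<\sigma'<\min(2\sigma,1/n),\qquad \mathsf w=e^{-\sigma'|\theta|},\qquad \mathsf w_-=\min(1,e^{\sigma'\theta}).$$

## §2. Reformulation, background solutions and an approximate solution

### §2.1. Reformulation

Define $q$ by $\kappa\rho=\varrho(q)=(1+\frac{\gamma-1}{\gamma}q)^{1/(\gamma-1)}$, and put $\mathsf c^2=\gamma+(\gamma-1)q$. Then $\kappa q$ is the enthalpy up to a constant, and $\epsilon\mathsf c$ is the sound speed. Set
$$\theta=\log\mathcal M,\qquad \zeta=t+\kappa Hh,\qquad \mathbf u=(1+\kappa W)\omega+\kappa v,\qquad W=w-bzh,\qquad v\perp\omega .$$
The unknown is $\mathbf U=(q,w,v,h)$, a function of $(\theta,z,\omega)$, with $h$ independent of $z$.

Let $d_1=S\nabla_\omega\log\mathcal M$ and $d_2=S\nabla_\omega\log H$, with gradients at fixed $t$. From now on $\nabla$ is the gradient on the sphere at fixed $(\theta,z)$. Put
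$$E=h(1+\kappa zhS)^{-1},\qquad \nabla^S=S\nabla+d_1\partial_\theta,\qquad N=E(d_2+h^{-1}\nabla^Sh),\qquad \nabla^\sharp=E\nabla^S-zN\partial_z .$$
Since $\partial_t\theta=1/H$ and $\nabla_x=\omega\partial_r+(B+r)^{-1}\nabla_\omega$, the chain rule gives
$$Hh\nabla_x=\kappa^{-1}\omega\partial_z+\nabla^\sharp,\qquad Hh(\partial_t+\mathbf u\cdot\nabla_x)=\mathbb D:=h\partial_\theta+\big(w-z(h_\theta+h)\big)\partial_z+\kappa v\cdot\nabla^\sharp .$$
Also $\mathbb D\omega=\kappa ESv$. Hence (1.1) becomes
$$\begin{aligned}
\mathcal F_1&:=q_z+\kappa\mathbb DW-\kappa^2v\cdot ESv=0,\\
\mathcal F_2&:=\mathsf c^{-2}\mathbb Dq+W_z+(1+\kappa W)\operatorname{tr}(ES)+\kappa\nabla^\sharp\cdot v=0,\\
\mathcal F_3&:=(\mathbb Dv)^\top+(1+\kappa W)ESv+\nabla^\sharp q=0,
\end{aligned}\tag{2.1}$$
where $\top$ is the projection orthogonal to $\omega$.

The shock has normal direction $\omega-\kappa N$, and $\partial_t\zeta=1+\kappa Y$ with $Y=h_\theta+(1-b)h$. So the jump conditions at $z=1$ are
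$$\begin{aligned}
\mathcal F_4&:=v+(1+\kappa W)N=0,\\
\mathcal F_5&:=h_\theta+h-w-(1+\kappa Y)/\varrho-\kappa(1+\kappa W)|N|^2=0,\\
\mathcal F_6&:=\varrho^\gamma-\kappa^\gamma-(1+\kappa Y)(1+\kappa W)=0.
\end{aligned}\tag{2.2}$$
Condition (1.2) is $w=0$ at $z=0$. We impose it on all functions $\mathbf U$ and on all perturbations below.

Let $\mathcal J\mathbf U$ be the list consisting of $q,w,v,h$, their first derivatives in $(\theta,\omega)$, and $q_z,w_z,w/z,zv_z$. Near $q=0$, $h=1$, $\kappa=0$, the operator $\mathcal F=(\mathcal F_1,\dots,\mathcal F_6)$ is an analytic function of $\mathcal J\mathbf U$ and of $(\kappa,\kappa^\gamma)$, regarded as two independent parameters. In (2.2) only $h$ is differentiated. The body enters only through $\mathcal G=(S,d_1,d_2)$ and the first derivatives of $b$.

### §2.2. Background solutions

Let $\mathcal H$ be the class of families of functions, indexed by $\kappa$, with the following properties. They are continuous in $z\in(0,1]$. They are holomorphic in $(\theta,\omega)$ on the product of a strip $|\operatorname{Im}\theta|<c$ and a complex neighborhood of the sphere. They are bounded there by $C\mathsf w(\operatorname{Re}\theta)$. The neighborhood and $C$ are independent of $z$ and $\kappa$. After shrinking the neighborhood, $\mathcal H$ is stable under $\partial_\theta$ and $\nabla$.

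**Lemma 2.1.** *The function $\mathcal G$ is bounded and holomorphic on such a neighborhood, and*
$$\mathcal G=O(e^{\operatorname{Re}\theta}),\qquad \mathcal G-(\mathrm{Id}/n,0,0)=O(e^{-\operatorname{Re}\theta/n}).$$
*If $F,g\in\mathcal H$ are tangent fields, then the solution of*
$$(\partial_\theta-z\partial_z+S)v=F,\qquad v|_{z=1}=g \tag{2.3}$$
*satisfies $v,zv_z\in\mathcal H$.*

**Proof.** The function $\mathcal M$ is a polynomial in $t$ with positive analytic coefficients, lowest power $t$ and highest term $t^n/n$. For $\omega$ near the real sphere and $|\arg t|$ small, $\partial\theta/\partial\log t$ is close to $[1,n]$. So $\log t$ is holomorphic in $(\theta,\omega)$ on a strip. The two expansions follow from (1.4).

The matrix $\Phi(\theta,\theta')=(B+t(\theta))^{-1}(B+t(\theta'))$ solves $\partial_\theta\Phi+S\Phi=0$. With $y=-\log z$,
$$v=\Phi(\theta,\theta-y)g(\theta-y)+\int_0^y\Phi(\theta,\theta-s)F(\theta-s,ze^s)\,ds .$$
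Since $\sigma'<1/n$, we have $|\Phi(\theta,\theta-s)|\,\mathsf w(\theta-s)\le Ce^{-cs}\mathsf w(\theta)$. Thus $v\in\mathcal H$, and the equation gives $zv_z\in\mathcal H$. ∎

At $\kappa=0$, system (2.1)–(2.2) has the solution $\mathbf U^0=(0,0,v^0,1)$, where $v^0$ solves (2.3) with $F=0$ and $g=-d_2$. Explicitly,
$$v^0=-(B+t)^{-1}(\nabla_\omega H)(t_z,\omega). \tag{2.4}$$

Let $\mathcal F^-$ and $\mathcal F^+$ be the operators obtained from $\mathcal F$ by replacing $\mathcal G$ with $0$ and $(\mathrm{Id}/n,0,0)$, respectively. The first describes a plane piston. The second describes $K=\{0\}$, for which $H=t/n$. Put $\mathbf U^*=(0,0,0,1)$.

**Lemma 2.2.** *For small $\kappa$, the equations $\mathcal F^\pm=0$ have solutions $\mathbf U^\pm=(q^\pm(z),w^\pm(z),0,h^\pm)$, with $h^\pm$ constant. They are analytic in $(\kappa,\kappa^\gamma)$, and $\mathbf U^\pm=\mathbf U^*+O(\kappa)$ with any fixed number of derivatives. The state $\mathbf U^-$ is constant with $w^-=0$, and $\mathbf U^+$ is Taylor's solution.*

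**Proof.** For such functions, the linearization at $\kappa=0$ and $\mathbf U^*$ is
$$\big(\dot q_z,\ \ \dot w_z-\gamma^{-1}z\dot q_z,\ \ (\dot h-\dot w+\dot q/\gamma)|_{z=1},\ \ \dot q|_{z=1}\big).$$
It is invertible, so the implicit function theorem applies in $C^k[0,1]$. For $\mathcal F^-$ it also applies among constant states with $w=0$. ∎

### §2.3. An approximate solution

With $\chi_0=e^\theta/(1+e^\theta)$, put
$$\mathbf U^1=\mathbf U^0+\chi_0(\mathbf U^+-\mathbf U^*)+(1-\chi_0)(\mathbf U^--\mathbf U^*).$$

**Proposition 2.3.** *For every integer $N_2\ge1$ there is $\mathbf U^a$ such that $\mathcal J(\mathbf U^a-\mathbf U^1)\in\kappa\mathcal H$ and $\mathcal F(\mathbf U^a)\in\kappa^{N_2}\mathcal H$.*

**Proof.** By Lemmas 2.1 and 2.2, $\mathcal F(\mathbf U^1)=O(\mathsf w)$, uniformly for small complex values of the two parameters. It vanishes when both parameters vanish. The Schwarz lemma gives $\mathcal F(\mathbf U^1)\in\kappa\mathcal H$.

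Let $\mathcal L^0$ be the linearization at $\kappa=0$ and $\mathbf U^0$. The equation $\mathcal L^0\dot{\mathbf U}=F$ is triangular:
$$\dot q=F_6-\int_z^1F_1\,dz',\qquad \dot w=\int_0^z\big(F_2-\gamma^{-1}(\partial_\theta-z'\partial_{z'})\dot q\big)\,dz',$$
$$\dot h=\int_0^\infty e^{-s}(F_5+\dot w-\dot q/\gamma)(\theta-s,1,\omega)\,ds .$$
Then $\dot v$ solves (2.3) with known data. So $F\in\mathcal H$ implies $\mathcal J\dot{\mathbf U}\in\mathcal H$.

Set $\mathbf U^{j+1}=\mathbf U^j-(\mathcal L^0)^{-1}\mathcal F(\mathbf U^j)$ for $j\ge1$. Along the segment from $\mathbf U^j$ to $\mathbf U^{j+1}$, the coefficients of $\mathcal F'-\mathcal L^0$ are $O(\kappa)$. By induction, $\mathcal F(\mathbf U^j)\in\kappa^j\mathcal H$. Take $\mathbf U^a=\mathbf U^{N_2}$. ∎

## §3. Existence on a long time interval

### §3.1. Function spaces

Let $f_\ell$ be the projection of $f$ on the spherical harmonics of degree $\ell$, and put $|f_\ell|=\sup_z\|f_\ell\|_{L^2(\mathbb S^{n-1})}$. For $0<R_0\le1$, let
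$$R(\theta)=R_0\Big(\frac34-\frac{\arctan\theta}{2\pi}\Big),\qquad \Lambda=-R'=\frac{R_0}{2\pi(1+\theta^2)} .$$
Given an interval $\mathcal I$ and a weight $\mathsf m(\theta)>0$, define
$$\mathsf m_{j\ell}=\mathsf m\,j!\,R^{-j}e^{-R\ell},\qquad \|f\|_{k,\mathsf m}=\sum_{j,\ell\ge0}(1+j+\ell)^k(1+\ell)^n\sup_{\mathcal I}\frac{|\partial_\theta^jf_\ell|}{\mathsf m_{j\ell}} . \tag{3.1}$$

The product $f_{\ell_1}g_{\ell_2}$ contains only degrees between $|\ell_1-\ell_2|$ and $\ell_1+\ell_2$. Also $\|f_\ell\|_{L^\infty}\le C(1+\ell)^{n/2-1}\|f_\ell\|_{L^2}$. With Leibniz's rule these facts give
$$\|fg\|_{k,\mathsf m\mathsf m'}\le C\|f\|_{k,\mathsf m}\|g\|_{k,\mathsf m'},\qquad \|(\partial_\theta f,\nabla f)\|_{k,\mathsf m}\le CR_0^{-1}\|f\|_{k+1,\mathsf m}, \tag{3.2}$$
with $C$ independent of $R_0$ and $\mathcal I$.

Vectors are measured componentwise. For tangent fields we may instead use the decomposition into gradients of spherical harmonics and divergence free fields. This shifts degrees by at most one and gives an equivalent norm.

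An element of $\mathcal H$ satisfies $|\partial_\theta^jf_\ell|\le Cj!\,c^{-j}e^{-c\ell}\mathsf w$. So $\|f\|_{k,\mathsf w}\le C$ when $R_0$ is small. Once $N_2$ is chosen, we fix $R_0$ so that this applies to all functions constructed in §2. Constants may depend on $N_2$ and $R_0$ unless stated otherwise. Exponents of $\kappa$ denoted by $p$ or $p_1$ never do.

Put
$$\|\mathbf U\|_{\mathbb X,\mathsf m}=\|(q,w,v)\|_{1,\mathsf m}+\|(q_z,w_z,zv_z)\|_{0,\mathsf m}+\|h\|_{2,\mathsf m},$$
$$\|F\|_{\mathbb Y,\mathsf m}=\|(F_1,F_2,F_3)\|_{0,\mathsf m}+\|(F_4,F_5,F_6)\|_{1,\mathsf m}.$$
Note that $\|w/z\|_{0,\mathsf m}\le\|w_z\|_{0,\mathsf m}$.

Let $\mathcal N(\mathbf V)$ be the quadratic remainder of $\mathcal F$ at $\mathbf U^a$, or of $\mathcal F^+$ at $\mathbf U^+$. By (3.2) and power series expansion,
$$\|\mathcal N(\mathbf V)-\mathcal N(\mathbf V')\|_{\mathbb Y,\mathsf m^2}\le C\big(\|\mathbf V\|_{\mathbb X,\mathsf m}+\|\mathbf V'\|_{\mathbb X,\mathsf m}\big)\|\mathbf V-\mathbf V'\|_{\mathbb X,\mathsf m}, \tag{3.3}$$
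provided $\|\mathbf V\|_{\mathbb X,1}$ and $\|\mathbf V'\|_{\mathbb X,1}$ are at most $\kappa$.

### §3.2. The linearized operator

In the rest of §3 we work on $\mathcal I=(-\infty,\theta_1]$, where $\theta_1=N_1\log(1/\kappa)$ and $N_1\ge1$ is fixed. Write the perturbation of $\mathbf U^a$ as
$$\mathbf V=(\tilde q,\ \epsilon^{-1}\tilde w,\ \epsilon^{-3/2}\tilde v,\ \epsilon^{-1}\tilde h),$$
and multiply $\mathcal F_1,\dots,\mathcal F_6$ by $\epsilon^{-1},1,\epsilon^{3/2},\epsilon^{3/2},\epsilon,\epsilon^{-1}$.

In these variables, the linearization $\mathcal L^-$ of $\mathcal F^-$ at $\mathbf U^-$ is given by
$$\begin{gathered}
D_-\tilde w+\epsilon^{-1}\tilde q_z=F_1,\qquad \mathsf c^{-2}D_-\tilde q+\epsilon^{-1}\tilde w_z=F_2,\qquad D_-\tilde v=F_3,\\
\tilde v=F_4,\qquad \alpha_1(\tilde h_\theta+\tilde h)-\tilde w+\epsilon\alpha_2\tilde q=F_5,\qquad \epsilon^{-1}\varrho\tilde q-(\tilde h_\theta+\tilde h)-\alpha_3\tilde w=F_6 .
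\end{gathered}\tag{3.4}$$
Here $D_-=h^-(\partial_\theta-z\partial_z)$, and the second line holds at $z=1$. The numbers $\mathsf c,\varrho,\alpha_i$ are constants, with $\varrho,\alpha_1,\alpha_3=1+O(\kappa)$ and $\alpha_2=O(1)$.

**Lemma 3.1.** *The rescaled linearization of $\mathcal F$ at $\mathbf U^a$ equals $\mathcal L^-+\mathcal Z+\mathcal R$, where*
$$\mathcal Z\tilde{\mathbf V}=\big(-b\tilde w+2(b-b_\theta)z\tilde h,\ 0,\ S\tilde v,\ 0,\ 0,\ 2b\tilde h\big)$$
*and $\|\mathcal R\tilde{\mathbf V}\|_{\mathbb Y,\mathsf w_-\mathsf m}\le C\epsilon^{1/2}\|\tilde{\mathbf V}\|_{\mathbb X,\mathsf m}$ for every weight $\mathsf m$.*

**Proof.** Consider the unscaled coefficients of $\mathcal F'(\mathbf U^a)-(\mathcal F^-)'(\mathbf U^-)$. As in Proposition 2.3, each equals its value at $\kappa=0$ up to $O(\kappa\mathsf w_-)$. Write
$$\mathcal F_1=q_z+\kappa[\cdots],\qquad \mathcal F_6=\varrho^\gamma-1-\kappa^\gamma-\kappa[\cdots].$$
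The same statement holds for the two brackets. After rescaling, all these errors are $O(\epsilon^{1/2}\mathsf w_-)$.

It remains to compute at $\kappa=0$.

- The first bracket is $\mathbb Dw-b_\theta zh^2-bh(w-zh)$, and the second is $h_\theta+h+w-2bh$. They give the first and last entries of $\mathcal Z$.
- The operators $\mathcal F_2=\mathsf c^{-2}\mathbb Dq+w_z$ and $\mathcal F_5=h_\theta+h-w-1/\varrho$ do not contain $\mathcal G$.
- In $\mathcal F_3$ and $\mathcal F_4$, the only additional term acting on the perturbation of $v$ is $Sv$. The terms acting on the perturbations of $q,w,h$ have coefficients $O(\mathsf w_-)$, and rescaling multiplies them by at most $\epsilon^{1/2}$. ∎

**Lemma 3.2.** *Let $\mathsf m(0)=1$ and $\partial_\theta\log\mathsf m=\frac12(\sigma+\sigma')+C_*\mathsf w_-$. If $C_*$ is large enough, independently of $N_2$, then for small $\kappa$ the equation $(\mathcal L^-+\mathcal Z)\tilde{\mathbf V}=F$ has a solution, linear in $F$, with*
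$$\|\tilde{\mathbf V}\|_{\mathbb X,\mathsf m/\Lambda}\le C\|F\|_{\mathbb Y,\mathsf m\Lambda}.$$

**Proof.** First consider (3.4). The functions $\Psi_\pm=\tilde w\pm\tilde q/\mathsf c$ satisfy
$$(D_-\pm\epsilon^{-1}\mathsf c\,\partial_z)\Psi_\pm=F_1\pm\mathsf cF_2 .$$
At $z=0$ we have $\Psi_+=-\Psi_-$. Eliminating $\tilde h$ at $z=1$ gives $\tilde q=(2+O(\kappa))\epsilon\tilde w+O(\epsilon)(F_5,F_6)$. Hence
$$\Psi_-=\alpha_4\Psi_++O(\epsilon)(F_5,F_6),\qquad 0<\alpha_4<1 .$$

A characteristic crosses the layer in a time comparable to $\epsilon$. We define the solution by following the reflected characteristics back to $\theta=-\infty$. With $F^*(\theta)=\sup_{\theta'\le\theta}|(F_5,F_6)|$, this gives
$$|(\tilde q,\tilde w)|\le C\int_{-\infty}^\theta\big(|(F_1,F_2)|+F^*\big)+C\epsilon F^*(\theta).$$
The remaining equations give
$$|\tilde v|\le C\sup_{\theta'\le\theta}|F_4|+C\int_{-\infty}^\theta|F_3|,\qquad |\tilde h|\le C\int_{-\infty}^\theta e^{\theta'-\theta}|(\tilde q,\tilde w,F_5)|\,d\theta' .$$
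These bounds hold for each component $\partial_\theta^j(\cdot)_\ell$.

Now $\partial_\theta\log\mathsf m_{j\ell}\ge\sigma+C_*\mathsf w_-+(j+\ell)\Lambda$ and $|\Lambda'|\le\Lambda$. Therefore
$$\int_{-\infty}^\theta\big(\sigma+C_*\mathsf w_-+(j+\ell)\Lambda\big)\mathsf m_{j\ell}\le\mathsf m_{j\ell}(\theta),\qquad \int_{-\infty}^\theta e^{\theta'-\theta}\mathsf m_{j\ell}\le\frac{C\,\mathsf m_{j\ell}(\theta)}{(1+j+\ell)\Lambda(\theta)}. \tag{3.5}$$
The first inequality yields
$$\|(\mathcal L^-)^{-1}F\|_{1,\mathsf m}\le C\|F\|_{\mathbb Y,\mathsf m\Lambda},\qquad \|(\mathcal L^-)^{-1}\mathcal Z\tilde{\mathbf V}\|_{1,\mathsf m}\le C_0(\epsilon+C_*^{-1})\|\tilde{\mathbf V}\|_{1,\mathsf m}.$$
The constant $C_0$ involves only $\|(S,b_\theta)\|_{1,\mathsf w_-}$, which decreases when $R_0$ decreases. So $C_0$ is independent of $N_2$.

Take $C_*\ge4C_0$. A Neumann series gives a solution with $\|\tilde{\mathbf V}\|_{1,\mathsf m}\le C\|F\|_{\mathbb Y,\mathsf m\Lambda}$. The second inequality in (3.5) bounds $\|\tilde h\|_{2,\mathsf m/\Lambda}$. The three interior equations then bound $\tilde q_z$, $\tilde w_z$ and $z\tilde v_z$. ∎

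### §3.3. The nonlinear problem

**Proposition 3.3.** *Given $N_1$, if $N_2$ is large and then $\kappa$ is small, system (2.1)–(2.2) has a solution on $(-\infty,\theta_1]$ with*
$$\|\mathbf U-\mathbf U^a\|_{\mathbb X,e^{-\sigma|\theta|}}\le\kappa^{N_1+1}.$$

**Proof.** In the rescaled variables we must solve
$$(\mathcal L^-+\mathcal Z)\tilde{\mathbf V}=-\mathcal R\tilde{\mathbf V}-\tilde{\mathcal N}(\tilde{\mathbf V})-\tilde{\mathcal F}(\mathbf U^a).$$
On $(-\infty,\theta_1]$, for small $\kappa$, we have
$$\mathsf w\le C\mathsf m\Lambda,\qquad \mathsf w_-\Lambda^{-2}\le C\log^4\kappa,\qquad \mathsf m\Lambda^{-3}e^{\sigma|\theta|}\le\kappa^{-p_1},$$
where $p_1$ depends only on $N_1$ and $C_*$.

Use Lemma 3.2 to write the equation as a fixed point problem on the ball $\|\tilde{\mathbf V}\|_{\mathbb X,\mathsf m/\Lambda}\le\kappa^{N_2-1}$. The image of $0$ has norm at most $C\kappa^{N_2-1/2}$. By Lemma 3.1 and (3.3), the Lipschitz constant is at most
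$$C\epsilon^{1/2}\log^4\kappa+C\kappa^{N_2-3-p_1}.$$
For $N_2\ge N_1+p_1+4$ the map is a contraction. Its fixed point satisfies $\|\mathbf V\|_{\mathbb X,e^{-\sigma|\theta|}}\le\kappa^{N_2-2-p_1}$. ∎

## §4. The linearized problem at Taylor's solution

### §4.1. Reduction to ordinary differential equations

In this section $s=r/t\in[1,s_0]$, and $\rho,u,c$ are the density, velocity and sound speed of Taylor's solution. Put
$$a=s-u=\kappa(zh^+-w^+),\qquad M=a/c,\qquad \vartheta=\rho s^{n-1}.$$
The background equations are $(\vartheta a)'=n\vartheta$ and $c^2\rho'/\rho=au'$.

Let $\mathcal L^+$ be the linearization of $\mathcal F^+$ at $\mathbf U^+$. We pass to perturbations at a fixed physical point (the good unknown of [1]):
$$Q=\kappa(\dot q-zq_z^+\dot h/h^+),\qquad U=\kappa(\dot W-zW_z^+\dot h/h^+),\qquad V=\kappa\dot v,\qquad \xi=\kappa\dot h/n .$$
Then $\mathcal L^+$ becomes the usual linearization of (1.1) and (1.3), with shock displacement $t\xi$. These changes of unknowns and data cost only fixed powers of $\kappa$.

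Consider perturbations proportional to $t^{\lambda-1}$, where
$$\nu:=\operatorname{Re}\lambda\ge\nu_0:=(1-n\sigma')/2>0 .$$
The divergence free part of $sV$ satisfies a decoupled equation $(\lambda-a\partial_s)(sV)=f$, with data $g$ at $s_0$. It is bounded by $|g|+\sup|f|/\nu$.

For the rest, take $Q,U,\xi$ proportional to a spherical harmonic $\mathcal Y$ of degree $\ell$. Write $sV=\phi\nabla\mathcal Y$ and $L=\ell(\ell+n-2)$. Introduce the Bernoulli function and the mass flux
$$\mathcal B=Q-aU,\qquad J=\vartheta(U-aQ/c^2).$$
The equations are
$$\mathcal B'+\lambda U=f_1,\qquad J'+(\lambda+n-1)\frac{\vartheta Q}{c^2}-\frac{L\vartheta}{s^2}\phi=\vartheta f_2,\qquad (\lambda-a\partial_s)\phi+Q=f_3, \tag{4.1}$$
with $J(1)=0$. At $s=s_0$,
$$\mathcal B=\mathsf k\lambda\xi+g_1,\qquad J=(\lambda+n-1)(\rho-1)s_0^{n-1}\xi+g_2,\qquad \phi=-u\xi+g_3. \tag{4.2}$$
For $\ell=0$, the unknown $\phi$ and its equations are absent.

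To obtain (4.2), linearize (1.3) at the displaced shock, and use the background equations and $\rho u=(\rho-1)s_0$. The constant is $\mathsf k=\frac{d(\kappa q)}{d\mathsf s}-a\frac{du}{d\mathsf s}$, the derivatives being taken along the shock relations. By (2.2), these derivatives are $2\kappa+O(\kappa^2)$ and $1+O(\kappa)$. Since $a(s_0)=\kappa+O(\kappa^2)$, we have $\mathsf k=\kappa(1+O(\kappa))$.

The function $\psi=\phi+\mathcal B/\lambda$ measures the vorticity. It turns (4.1) into
$$(\lambda-a\partial_s)\psi=f_3-af_1/\lambda, \tag{4.3}$$
$$\mathcal B'+\lambda U=f_1,\qquad J'+(\lambda+n-1)\frac{\vartheta Q}{c^2}+\frac{L\vartheta}{\lambda s^2}\mathcal B=\vartheta f_4, \tag{4.4}$$
where $f_4=f_2+L\psi/s^2$.

We write $A\preceq A'$ if $A\le C\kappa^{-p}\big((|\lambda|+\ell)/\nu\big)^pA'$ for some $p$ depending only on $n$. Thus $|\lambda|\preceq\nu$ and $\ell\preceq\nu$. Norms in $s$ are supremum norms.

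**Lemma 4.1.** *For given $f_1$ and $f_4$, system (4.4) with $J(1)=0$ and $\mathcal B(s_0)=\mathcal B_0$ has a unique solution, and*
$$|(\mathcal B,J)|\preceq|(f_1,f_4)|/\nu+|\mathcal B_0| .$$

**Proof.** The quantity
$$U\bar J+\vartheta c^{-2}Q\bar{\mathcal B}=\vartheta\big(|U|^2+c^{-2}|Q|^2-2ac^{-2}\operatorname{Re}U\bar Q\big)$$
is real. Also $M=O(\epsilon)$ and $\operatorname{Re}(1/\lambda)>0$. Hence
$$\operatorname{Re}(J\bar{\mathcal B})'\le-\frac\nu2\vartheta\big(|U|^2+c^{-2}|Q|^2\big)+|f_1||J|+\vartheta|f_4||\mathcal B| .$$

Let $A=\max|(\mathcal B,J)|$ be attained at $s_*$. Multiply by $e^{-\nu|s-s_*|}$ and integrate. The derivative of the weight is absorbed, since $|J\mathcal B|\le C\epsilon\vartheta(|U|^2+c^{-2}|Q|^2)$. We get
$$\nu\int e^{-\nu|s-s_*|}|(\mathcal B,J)|^2ds\preceq A\big(|(f_1,f_4)|/\nu+|\mathcal B_0|\big).$$
If $A\ge|(f_1,f_4)|/\nu$, then (4.4) gives $|(\mathcal B,J)'|\preceq\nu A$. So $|(\mathcal B,J)|\ge A/2$ on an adjacent interval of length $\succeq1/\nu$, and the left side is $\succeq A^2$. This proves the estimate. Existence follows from uniqueness, since this is a linear two-point problem. ∎

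### §4.2. The stability function

Let $f_1=f_2=f_3=g_1=g_3=0$, and leave aside the condition on $J(s_0)$. Define
$$T=\int_s^{s_0}\frac{ds'}{a(1-M^2)}\in[0,\infty),\qquad G=-\int_s^{s_0}\frac{a\,ds'}{c^2-a^2},\qquad y=-e^{\lambda G}\mathcal B/\lambda .$$
In §4.2 a prime means $d/dT$. Substitution gives
$$J=-e^{-\lambda G}\vartheta y'/a,\qquad e^{\lambda G}\psi=\psi(s_0)e^{-\lambda T},$$
and
$$(\mathsf py')'=\mathsf p\Pi y+\mathsf pM^2k^2\mathsf f\,\psi(s_0)e^{-\lambda T},\qquad \Pi=M^2\big(\lambda(\lambda+n-1)+k^2\mathsf f\big). \tag{4.5}$$
Here $\mathsf p$ and $\mathsf f$ are $e^{(n-1)G}\vartheta/a$ and $(c^2-a^2)/s^2$, divided by their values at $s_0$. The constant $k^2$ is the value of $L(c^2-a^2)/s^2$ at $s_0$. The boundary conditions are
$$\mathsf py'\to0\ \ (T\to\infty),\qquad y(0)=-\mathsf k\xi,\qquad \psi(s_0)=\frac{u-\mathsf k}{\mathsf k}\,y(0).$$

Let $M_0=M(s_0)$ and $\mathsf g=e^{nT}\mathsf p\mathsf fM^2/M_0^2$. The identity $(\vartheta a)_s=n\vartheta$ gives $a_s=n$ at the piston. With Lemma 2.2, this shows that $nT=-\log z+O(\kappa)$ and
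$$\mathsf pe^{-nT},\quad Me^{nT}/M_0,\quad \mathsf f,\quad \mathsf g\ =\ 1+O(\kappa),\qquad M_0^2=\kappa/\gamma+O(\kappa^2). \tag{4.6}$$
These expansions hold with any fixed number of $T$-derivatives.

By Lemma 4.1 there is a bounded solution $Z$ of $(\mathsf pZ')'=\mathsf p\Pi Z$ with $Z(0)=1$ and $\mathsf pZ'\to0$. Put
$$\mu=-Z'(0),\qquad I=\int_0^\infty e^{-(\lambda+n)T}\mathsf gZ\,dT,\qquad \mathcal E=\mu+\alpha(\lambda+n-1)+\beta k^2I,$$
where, at $s=s_0$,
$$\alpha=\frac{a(\rho-1)}{\rho\mathsf k}=1+O(\kappa),\qquad \beta=M_0^2\frac{u-\mathsf k}{\mathsf k}=\frac1\gamma+O(\kappa).$$
Green's formula for $y$ and $Z$ gives $y'(0)=-(\mu+\beta k^2I)y(0)$. Therefore
$$J-(\lambda+n-1)(\rho-1)s_0^{n-1}\xi=-\frac{\vartheta\mathsf k}{a}\,\mathcal E\,\xi\quad\text{at }s=s_0. \tag{4.7}$$

**Lemma 4.2.** *For small $\kappa$, one has $|\mathcal E|\ge c\nu$ for all $\nu\ge\nu_0$ and all $k\ge0$.*

**Proof.** Integration by parts gives
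$$\mu=\int_0^\infty\mathsf p\big(|Z'|^2+\Pi|Z|^2\big)dT. \tag{4.8}$$
Dividing by $\lambda$, we obtain
$$\operatorname{Re}(\mu/\lambda)\ge cM_0^2\|Z\|^2,\qquad \|Z\|:=\int_0^\infty e^{-nT}|Z|\,dT. \tag{4.9}$$
If $\operatorname{Re}\Pi\ge0$, then
$$(\mathsf p(|Z|^2)')'\ge2\mathsf p\operatorname{Re}\Pi\,|Z|^2\ge0, \tag{4.10}$$
so $|Z|$ is nonincreasing.

Put $k_0=M_0k$. Let $C_1$ be a large constant, to be fixed in Steps 3 and 4.

*Step 1. The region $|\lambda|\le C_1(1+k_0)$.* We claim that $\operatorname{Re}I\ge0$ and $\operatorname{Re}\mu\ge-1/2$ for small $\kappa$. This implies $\operatorname{Re}\mathcal E\ge c\nu$. If the claim fails, take a sequence of counterexamples with $\kappa\to0$ and pass to subsequences.

Suppose $k_0\to nk_*<\infty$ and $\lambda\to\lambda_*$. The equation for $Z$ is regular in the variable $e^{-nT}$, and
$$Z\to\cosh(k_*e^{-nT})/\cosh k_* .$$
So $\mu\to nk_*\tanh k_*\ge0$. Also $I\to\sum_{j\ge0}c_j/(\lambda_*+n+2jn)$ with $c_j\ge0$ and $c_0>0$. This limit has positive real part.

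Suppose $k_0\to\infty$ and $\lambda/k_0\to\lambda_*$. Then $\Pi=k_0^2e^{-2nT}(1+o(1))$. By (4.10) and comparison, $|Z|\le Ce^{-ck_0\min(T,1)}$. The functions $Z(T/k_0)$ converge to $e^{-T}$, locally in $C^1$. Hence $\mu/k_0\to1$ and $k_0I\to1/(1+\lambda_*)$, with $\operatorname{Re}\lambda_*\ge0$.

Both alternatives contradict the choice of the sequence.

*Step 2. An expansion for $|\lambda|\ge C_1(1+k_0)$.* Put $\lambda_1=\lambda+n$ and $\delta=\kappa+k_0^2/|\lambda|^2$. Then $\Pi$ and its derivatives are $O(\delta|\lambda|^2)$.

For a function $\varphi$ with bounded derivatives, let $\varphi_1=(\lambda_1-\partial_T+\mathsf p'/\mathsf p)\varphi$. Two integrations by parts give
$$\int_0^\infty e^{-\lambda_1T}\big[(\lambda_1-\partial_T)\varphi_1-\Pi\varphi\big]Z\,dT=\varphi_1(0)-\mu\varphi(0).$$
The bracket equals $(\lambda_1^2-\Pi)\varphi+\mathcal P\varphi$, where $\mathcal P$ is a differential operator with coefficients $O(|\lambda|)$. Choose
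$$\varphi=\sum_{i=0}^3\big(-(\lambda_1^2-\Pi)^{-1}\mathcal P\big)^i(\lambda_1^2-\Pi)^{-1}\mathsf g .$$
Then the bracket is $\mathsf g+O(|\lambda|^{-4})$, and $\varphi=\lambda^{-2}(1+O(\delta+|\lambda|^{-1}))$, both with derivatives.

It follows that $(\lambda_1-\partial_T)\varphi_1=1+O(\delta+|\lambda|^{-4})$, again with derivatives. Iterating this relation four times gives $\varphi_1=\lambda_1^{-1}(1+O(\delta+|\lambda|^{-4}))$. Thus
$$I=\frac{1+O(\delta)}{\lambda_1}-\frac{\mu}{\lambda^2}\big(1+O(\delta+|\lambda|^{-1})\big)+O(|\lambda|^{-4})(1+\|Z\|). \tag{4.11}$$
Fix $\beta_1\in(1/\gamma,1)$.

*Step 3. The part of this region where $|\lambda|^2\le\beta_1k^2$.* Here $\operatorname{Re}\Pi$ and $|\Pi|$ are both comparable to $k_0^2e^{-2nT}$. So $|Z|\le1$, and the equation gives $|\mu|\le C(1+k_0)$. By (4.8) and the trace inequality on $[0,\min(1,1/k_0)]$,
$$|\mu|\le C\operatorname{Re}\mu,\qquad \operatorname{Re}\mu\ge c\min(k_0,k_0^2).$$

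Moreover $\delta\le Ck_0^2/|\lambda|^2$, whence $\delta|\lambda|\le CC_1^{-1}\operatorname{Re}\mu$. Use $-\bar\lambda^2=|\lambda|^2-2\nu\bar\lambda$ in (4.11). This gives
$$|\lambda|^2\operatorname{Re}I\ge\tfrac12(\nu+n)+\operatorname{Re}\mu-CC_1^{-1}(1+\nu+\operatorname{Re}\mu)>0$$
for large $C_1$. So $\operatorname{Re}\mathcal E\ge\alpha\nu$.

*Step 4. The part where $|\lambda|^2\ge\beta_1k^2$.* Let $x=\beta k^2/\lambda^2$. Then $|x|\le1-c$; this is where $\gamma>1$ is used. By (4.11),
$$\frac{\mathcal E}{\lambda}=(1+x)+(1-x)\frac\mu\lambda+O(\kappa+C_1^{-1})\Big(1+\Big|\frac\mu\lambda\Big|\Big)+O(|\lambda|^{-3})\|Z\| .$$
Since $\operatorname{Re}\frac{1+x}{1-x}\ge c$ and $\operatorname{Re}(\mu/\lambda)\ge0$, the sum of the first two terms has modulus at least $c(1+|\mu/\lambda|)$.

If $|\lambda|\ge M_0^{-1/2}$, then (4.9) gives $|\lambda|^{-3}\|Z\|\le C|\lambda|^{-1}|\mu/\lambda|^{1/2}$. Otherwise $|\Pi|\le CM_0e^{-2nT}$, and $Z=1+O(M_0)$. In either case the errors are absorbed for large $C_1$ and small $\kappa$. So $|\mathcal E|\ge c|\lambda|$. ∎

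### §4.3. Resolvent estimate

**Lemma 4.3.** *Problem (4.1)–(4.2) has a unique solution, holomorphic in $\lambda$, and*
$$|U|+|Q|+\ell|\phi|+\nu|\xi|\preceq A:=\nu^{-1}|(f_1,f_2,\ell f_3)|+|(g_1,g_2,\ell g_3)| .$$

**Proof.** First take $\xi=0$ and ignore the condition on $J(s_0)$. Solve (4.3) with $\psi(s_0)=g_3+g_1/\lambda$. Integration along the characteristic gives $\ell|\psi|\preceq A$, so $|f_4|\preceq\nu A$. Lemma 4.1 with $\mathcal B_0=g_1$ gives $|(\mathcal B,J)|\preceq A$.

To this solution add the one described in §4.2. By (4.7) and Lemma 4.2, exactly one value of $\xi$ restores the condition on $J(s_0)$, and $\nu|\xi|\preceq A$. The added solution has $|\psi|\le C|\xi|$ and $|\mathcal B(s_0)|\le|\lambda\xi|$. So Lemma 4.1 bounds it by $\preceq A$ as well. Each step is holomorphic in $\lambda$. ∎

### §4.4. Weighted estimate

For $j_0\in\mathbb N$, insert the factor $\min(1,2^{j_0-j})$ in the sum (3.1), and call the result a *truncated norm*. This factor is submultiplicative in $j$, and changes by a bounded amount under a bounded shift of $j$. Hence (3.2) and (3.3) hold for the truncated norms, uniformly in $j_0$.

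**Proposition 4.4.** *Let $\mathcal I=[\theta_1-1,\theta_2]$ with $2\le\theta_1\le\theta_2$, and let $\mathsf m=e^{-\sigma'(\theta-\theta_1)}$. There is $p=p(n)$ such that every $\mathbf V$ of finite norm satisfies*
$$\|\mathbf V\|_{\mathbb X,\mathsf m\Lambda^{-p}}\le C\kappa^{-p}\big(\|\mathcal L^+\mathbf V\|_{\mathbb Y,\mathsf m}+\|\mathbf V\|_{\mathrm{in}}\big).$$
*Here $\|\cdot\|_{\mathrm{in}}$ is the norm $\|\cdot\|_{\mathbb X,1}$ on $[\theta_1-1,\theta_1]$. The same holds for the truncated norms, and $C$ is independent of $\theta_1,\theta_2,j_0$.*

**Proof.** We allow $p$ to increase from line to line. Recall that $\theta=n\log t+\text{const}$ for $\mathcal F^+$.

First let $\mathbf V=(\dot q,\dot w,\dot v,\dot h)$ have one degree $\ell$ and compact support in $\theta$, and let $F=\mathcal L^+\mathbf V$. Fix $\nu\ge\nu_0$. The Laplace transform of $t\mathbf V$ in $\log t$ is given by Lemma 4.3.

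Divide the solution operator of that lemma by $(\lambda+\nu)^{p+2}$. The quotient is holomorphic for $\operatorname{Re}\lambda\ge\nu$ and decays like $|\lambda|^{-2}$ there. So it is the Laplace transform of a kernel that vanishes for negative times. Estimating the kernel on the line $\operatorname{Re}\lambda=\nu$ gives
$$|(\dot q,\dot w,\dot v)|+\nu|\dot h|\le C\kappa^{-p}\Big(1+\frac\ell\nu\Big)^p\sum_{i\le p}\nu^{-i}\int_{-\infty}^\theta e^{(\nu-1)(\theta-\theta')/n}\big(|\partial_\theta^iF_{1,2,3}|+\nu|\partial_\theta^iF_{4,5,6}|\big)d\theta'. \tag{4.12}$$
Only past times occur in (4.12), so no support condition is needed in the future.

For general $\mathbf V$, apply (4.12) to $\chi\,\partial_\theta^j\mathbf V_\ell$. Here $\chi(\theta)$ vanishes near $\theta_1-1$ and equals $1$ for $\theta\ge\theta_1$. The commutator $[\mathcal L^+,\chi]$ is of order zero, and its contribution is bounded using $\|\mathbf V\|_{\mathrm{in}}$. At a given time $\theta$, choose
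$$\nu=\nu_0+\tfrac n2(j+\ell)\Lambda(\theta).$$

Since $\Lambda$ decreases on $\mathcal I$, for $\theta'\le\theta$ we have
$$e^{(\nu-1)(\theta-\theta')/n}\,\mathsf m_{j\ell}(\theta')\le e^{-\nu(\theta-\theta')/n}\,\mathsf m_{j\ell}(\theta).$$
Integration therefore gains a factor $n/\nu$. Furthermore,
$$c(1+j+\ell)\Lambda(\theta)\le\nu\le C(1+j+\ell),\qquad \mathsf m_{j+i,\ell}\le C(1+j)^i\mathsf m_{j\ell}\quad(i\le p).$$
So each factor $\ell/\nu$ and each extra derivative $\nu^{-1}\partial_\theta$ costs at most $C/\Lambda(\theta)$. Each factor $1/\nu$ gains one power of $1+j+\ell$ at the same cost.

Summation over $j$ and $\ell$ bounds $\|(\dot q,\dot w,\dot v)\|_{1,\mathsf m\Lambda^{-p}}$ and $\|\dot h\|_{2,\mathsf m\Lambda^{-p}}$. Finally, the interior equations can be solved for $\dot q_z$, $\dot w_z$ and $z\dot v_z$, which bounds the remaining terms. ∎

## §5. Proof of Theorem 1.1

**Step 1. Global existence.** Let $p$ be given by Proposition 4.4, and set $N_1=(2p+4)/(\sigma'-\sigma)$. Choose $N_2$ by Proposition 3.3, then $R_0$, and then $\kappa$ small. We obtain a solution $\mathbf U$ for $\theta\le\theta_1=N_1\log(1/\kappa)$.

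Put $\mathbf V=\mathbf U-\mathbf U^+$. By Propositions 2.3 and 3.3,
$$\|\mathbf V\|_{\mathrm{in}}\le Ce^{-\sigma'\theta_1}=C\kappa^{2p+4}e^{-\sigma\theta_1}.$$
Wherever the solution exists,
$$\mathcal L^+\mathbf V=-\mathcal N(\mathbf V)-\big(\mathcal F(\mathbf U)-\mathcal F^+(\mathbf U)\big).$$
By Lemma 2.1, the last bracket is $O(e^{-\sigma'\theta})$.

Let $A(\theta_2)$ be a truncated $\mathbb X$-norm of $\mathbf V$ on $[\theta_1-1,\theta_2]$, with weight $e^{-\sigma(\theta-\theta_1)}$. We have $\sigma'<2\sigma$, and on this interval
$$\Lambda^{-p}e^{-(\sigma'-\sigma)(\theta-\theta_1)}\le C\theta_1^{2p}\le\kappa^{-1}.$$
Proposition 4.4 and (3.3) therefore give
$$A\le C_2\kappa^{-p-1}\big(A^2+e^{-\sigma'\theta_1}\big) \tag{5.1}$$
as long as $A\le\kappa^{p+2}$. Enlarge $C_2$ so that $A_*:=2C_2\kappa^{-p-1}e^{-\sigma'\theta_1}\ge\|\mathbf V\|_{\mathbb X,e^{-\sigma(\theta-\theta_1)}}$ on $[\theta_1-1,\theta_1]$. For small $\kappa$ we have $2A_*\le\kappa^{p+2}$, and (5.1) shows that $A\le2A_*$ implies $A\le A_*$.

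Suppose the solution exists up to $\theta_2\ge\theta_1$, with untruncated norm at most $A_*$. Its Taylor series in $\theta$ extends it to $\theta_2+R_0/4$. The extension solves (2.1)–(2.2) by the identity theorem.

Since $R/2+R_0/4\le R$, every truncated norm of the extension is finite. By dominated convergence it is continuous in the right endpoint. Hence it stays at most $A_*$ up to $\theta_2+R_0/4$. Letting $j_0\to\infty$ gives the same bound for the untruncated norm. By induction, the solution exists for all $\theta$.

**Step 2. The estimates.** We have $A_*\le\kappa e^{-\sigma\theta_1}$. For $\theta\ge\theta_1-1$ we also have $\mathbf U^1-\mathbf U^+=O(e^{-\sigma'\theta})=O(\kappa e^{-\sigma\theta})$. With Propositions 2.3 and 3.3, this yields
$$\|\mathbf U-\mathbf U^1\|_{\mathbb X,e^{-\sigma|\theta|}}\le C\kappa\quad\text{on }\mathbb R. \tag{5.2}$$

Since $\mathbf U^1=\mathbf U^0+O(\kappa)$, part (i) follows from (2.4). For $t\ge1$ we have $e^{-\sigma\theta}\le Ct^{-m_0}$ and $H/t=1/n+O(1/t)$. Part (ii) then follows from (5.2) and the definition of $\mathbf U^1$. Part (i) also gives the entropy condition $\rho>1$ and $\zeta(0,\omega)=0$.

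**Step 3. Regularity.** By (5.2), $\mathcal J\mathbf U$ is analytic in $(\theta,\omega)$. For $z>0$, system (2.1) can be solved for $(q_z,w_z,v_z)$. So the solution is smooth in $\Omega_+\cup\Gamma$.

On compact time intervals in $(0,\infty)$, estimate (5.2) bounds all first spatial derivatives up to the piston, except $\mathbf a=\kappa\partial_rv$. We bound $\mathbf a$ through the vorticity.

Fix $\kappa$ and a bounded time interval $(0,t_1]$. As $t\to0$ we have $\mathcal G=O(t)$ and $W_z=O(t^\sigma)$. Therefore
$$\nabla_x\mathbf u=\omega\otimes\mathbf a+O(t^{\sigma-1})\,\omega\otimes\omega+O(1),\qquad \mathbf a\perp\omega .$$
The vorticity matrix $\varpi=\nabla_x\mathbf u-(\nabla_x\mathbf u)^{\mathsf T}$ satisfies
$$(\partial_t+\mathbf u\cdot\nabla_x)\varpi=-(\nabla_x\mathbf u)^2+\big((\nabla_x\mathbf u)^2\big)^{\mathsf T}.$$
Since $(\omega\otimes\mathbf a)^2=0$ and $|\mathbf a|\le|\varpi|+C$, the right side is $O(t^{\sigma-1})(1+|\varpi|)$.

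Along a particle path, $dz/d\theta=-z(1+O(\kappa))$. So each particle in $\Omega_+$ crossed the shock at a positive time. On the shock, $\mathcal F_4=0$ shows that $v$ and $v_\theta$ are $O(t)$, and then $\mathcal F_3=0$ gives $v_z=O(t)$. Thus $\varpi$ is bounded there. Gronwall's inequality bounds $\varpi$, and hence $\mathbf a$, for $t\le t_1$. The equations bound the time derivatives, so the flow is locally Lipschitz up to $\Sigma$.

Finally, (2.4) gives $v^0_z=H(B+t)^{-1}\nabla_\omega b$ at $z=1$. With (5.2), this proves the formula for the vorticity in Remark 1.2. The proof of Theorem 1.1 is complete. ∎

## References

[1] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173–230.

[2] G.-Q. Chen, S. Chen, D. Wang, Z. Wang, A multidimensional piston problem for the Euler equations for compressible flow, Discrete Contin. Dyn. Syst. 13 (2005), 361–383.

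[3] S. Chen, A singular multi-dimensional piston problem in compressible flow, J. Differential Equations 189 (2003), 292–317.

[4] G. G. Chernyi, Introduction to Hypersonic Flow, Academic Press, 1961.

[5] J. J. Erpenbeck, Stability of step shocks, Phys. Fluids 5 (1962), 1181–1187.

[6] D. Ginsberg, I. Rodnianski, The stability of irrotational shocks and the Landau law of decay, arXiv:2403.13568.

[7] P. Godin, Global shock waves in some domains for the isentropic irrotational potential flow equations, Comm. Partial Differential Equations 22 (1997), 1929–1997.

[8] O. Guès, Développement asymptotique de solutions exactes de systèmes hyperboliques quasilinéaires, Asymptotic Anal. 6 (1993), 241–269.

[9] S.-Y. Ha, H.-C. Huang, W.-C. Lien, Nonlinear stability of spherical self-similar flows to the compressible Euler equations, Quart. Appl. Math. 72 (2014), 109–136.

[10] E. Harabetian, A convergent series expansion for hyperbolic systems of conservation laws, Trans. Amer. Math. Soc. 294 (1986), 383–424.

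[11] D. Hu, Q. Li, Y. Zhang, On the one-dimensional piston model with large velocity variations, arXiv:2508.13971.

[12] J. Li, I. Witt, H. Yin, Global multidimensional shock waves for 2-D and 3-D unsteady potential flow equations, arXiv:1310.3470.

[13] A. Majda, The existence of multi-dimensional shock fronts, Mem. Amer. Math. Soc. 43, no. 281 (1983).

[14] C. Mouhot, C. Villani, On Landau damping, Acta Math. 207 (2011), 29–201.

[15] T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom. 12 (1977), 629–633.

[16] G. I. Taylor, The air wave surrounding an expanding sphere, Proc. Roy. Soc. London A 186 (1946), 273–292.

[17] P. Zhou, H. Yu, X. Zhang, Shock solutions of a 3D spherical piston problem for the compressible Euler equations, arXiv:2611.08260.
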